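\documentclass{amsproc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\numberwithin{equation}{section}
\numberwithin{thm}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\res}{res}

\begin{document}

\title{An elliptic Macdonald--Mehta integral for arbitrary root systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate an elliptic analogue of the Macdonald--Mehta integral for every
reduced root system, the exceptional ones included. The evaluation follows
from a product formula for the affine Macdonald polynomial of weight zero,
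the so-called correction factor. We determine this factor for the twisted
and untwisted affinizations of every reduced root system, by comparing its
singularities at roots of unity with its values at $q=0$ and $q=\infty$.
A closed formula for the principal specialization of affine Macdonald
polynomials follows.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Macdonald \cite{Mac82} conjectured, and Cherednik \cite{Ch95} proved, that
for any reduced root system $R$ the density
\[
\prod_{\alpha\in R}\frac{(x^\alpha;q_\alpha)}{(t_\alpha x^\alpha;q_\alpha)},
\qquad (x;q):=\prod_{j\ge0}(1-q^jx),
\]
integrates to a product. Cherednik \cite{Ch97} showed that this remains true
when the density is multiplied by a lattice theta function, which gives a
$q$-analogue of the Macdonald--Mehta integral. For Koornwinder's density of
type $BC_n$ \cite{Koo}, the basic integral is Gustafson's \cite{Gus}. Rains
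\cite{Rai06} turned two proofs of that integral into difference and integral
operators which construct the Koornwinder polynomials.

The $BC_n$ theory has an elliptic extension. There Gustafson's integral
becomes the elliptic Selberg integral, conjectured by van Diejen and
Spiridonov \cite{vDS} and proved in \cite{Rai10}. As \cite{Rai06} points
out, however, the method is confined to $BC_n$. To our knowledge, no elliptic
version of Macdonald's density has been integrated for any exceptional root
system. (The $G_2$ integral of Ito and Noumi \cite{IN} is of a different
kind, with no parameter $t$ attached to the long roots.) Our main result is
such an evaluation for every $R$.

Let $R$ be reduced and irreducible, with simple roots
$\alpha_1,\dots,\alpha_n$, root lattice $\bar Q$ and highest short root
$\vartheta$. Put $d_\alpha=(\alpha,\alpha)/2$, normalized to be $1$ on short
roots. Choose parameters $u_\alpha=1/t_\alpha$ depending only on the length
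of $\alpha$, and write $u^\beta=\prod_iu_{\alpha_i}^{\beta_i}$ for
$\beta=\sum_i\beta_i\alpha_i$. Set
\[
\theta(z;p)=(z;p)(p/z;p),\qquad
\Gamma(z;p,q)=\prod_{i,j\ge0}\frac{1-p^{i+1}q^{j+1}/z}{1-p^iq^jz}.
\]

\begin{thm}\label{thm:main}
Let $0<|q|,|u_\alpha|<1$, let $\kappa=u_\vartheta u^\vartheta$, and impose the
balancing condition $p=\kappa^2$. Write $q_\alpha,p_\alpha,\kappa_\alpha$ for
the $d_\alpha$-th powers of $q,p,\kappa$, and
$\Gamma_\alpha(z)=\Gamma(z;p_\alpha,q_\alpha)$. Then
\begin{align*}
\int\sum_{\beta\in\bar Q}q^{(\beta,\beta)/2}z^\beta
&\prod_{\alpha\in R_+}\theta(u^{2\alpha}z^\alpha;p_\alpha)
\frac{\Gamma_\alpha(u_\alpha^{-1}u^{2\alpha}z^\alpha)}
     {\Gamma_\alpha(q_\alpha u_\alpha u^{2\alpha}z^\alpha)}\,dz\\
&=\prod_{\alpha\in R_+}
\frac{\Gamma_\alpha(q_\alpha u^\alpha)\,
      \Gamma_\alpha(q_\alpha\kappa_\alpha u_\alpha^{-1}u^\alpha)}
     {\Gamma_\alpha(q_\alpha u_\alpha u^\alpha)\,
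      \Gamma_\alpha(q_\alpha\kappa_\alpha u^\alpha)}\,
\frac{(\kappa_\alpha u^{-\alpha};\kappa_\alpha)}
     {(\kappa_\alpha u_\alpha u^{-\alpha};\kappa_\alpha)},
\end{align*}
where $dz$ is normalized Haar measure on $\operatorname{Hom}(\bar Q,U(1))$.
\end{thm}

If $R$ is simply laced, with Coxeter number $h$ and exponents $m_i$, then
$p=u^{2h}$ and the right-hand side telescopes to
\[
\prod_{1\le i\le n}
\frac{\Gamma(qu;p,q)\,\Gamma(qu^h;p,q)}
     {\Gamma(qu^{m_i+1};p,q)\,\Gamma(qu^{h+m_i};p,q)}\,
\frac{(u^{m_i};u^h)}{(u^h;u^h)}.
\]
In terms of $x=u^2z$, the product in the integrand is the elliptic Macdonald
density $\prod_{\alpha\in R}\Gamma_\alpha(t_\alpha x^\alpha)/\Gamma_\alpha(x^\alpha)$
multiplied by the $q$-quasiperiodic factor
$\prod_{\alpha>0}\theta(t_\alpha x^{-\alpha};q_\alpha)/\theta(x^{-\alpha};q_\alpha)$.

The theorem comes from Macdonald theory for affine root systems. Etingof and
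Kirillov \cite{EK} defined affine Macdonald polynomials in type $A$. They
found that the expected denominator and evaluation formulas need a
correction factor, a power series in the nome. Rains, Sun and Varchenko
\cite{RSV} conjectured its value in type $A$, and proved the first cases
using the elliptic beta integral. Shiraishi \cite{Shi} proposed an explicit
type $A$ series and an evaluation formula for it; see also \cite{LNS,DFK}.
Our second result, Theorem \ref{thm:P0}, is a product formula for the
correction factor in arbitrary type, with $q$, the $t_\alpha$ and the nome
all independent.

To obtain it we need affine Macdonald polynomials in arbitrary type, and
Sections \ref{sec:diff} and \ref{sec:int} provide what is required. We
normalize them by the three-term relation \eqref{eq:three}. For finite root
systems this relation is a form of Cherednik's identity, established in
\cite{EV,CE}. In affine rank one it has the shape of the qKZB heat equation
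of Felder and Varchenko \cite{FV}, and of an identity proposed by Shakirov
\cite{Sha}. We solve it by an ordered product over rational slopes, a device
familiar from \cite{KS,GM}. The proof of Weyl group invariance adapts the
residue argument of Chalykh and Etingof \cite{CE}.

The main step is in Section \ref{sec:roots}. The logarithm of the correction
factor has coefficients rational in $q$. Its values at $q=0$ and $q=\infty$
are given by Macdonald's constant term identity. Its poles are simple and lie
at roots of unity, and each residue is the residue at $q=1$ for a rescaled
root system. These facts determine it. The control of the poles is modelled
on the admissible series of Kontsevich and Soibelman \cite{KS}, and the
rescaled root systems are those of Lusztig's quantum Frobenius map
\cite{Lus}.

We do not treat the additional parameters of the nonreduced root systems,
and we do not identify our polynomials with the traces of \cite{EK} or the
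series of \cite{Shi}. For classical $R$, Theorem \ref{thm:main} may also be
accessible from integrals of type $BC_n$; we have not pursued this.

\subsection*{Notation}
We use two affine root systems
$S=\{\alpha+ke_\alpha\delta:\alpha\in R,\ k\in\Z\}$: the \emph{twisted} one,
with $e_\alpha=d_\alpha$, and the \emph{untwisted} one, with $e_\alpha=1$.
When $R$ is simply laced they coincide, and we count $S$ as twisted. The
inner product extends to $Q=\bar Q\oplus\Z\delta$ with $(\delta,Q)=0$. The
extra simple root $\alpha_0$ is $\delta$ minus the highest short root in the
twisted case, and $\delta$ minus the highest root in the untwisted case. We
write $S_+$ for the positive roots, $Q_+$ for their nonnegative span,
$|\beta|$ for the height, and $W$ for the affine Weyl group. Note that $S$
contains no imaginary roots.

For $a\in S$, the quantities $d_a$, $e_a$, $u_a$ and $q_a=q^{d_a}$ depend
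only on the length of $a$, and $u^\beta$ is defined for $\beta\in Q$ as
before. We put
\[
p=x^\delta,\quad\kappa=u^\delta,\quad p_a=p^{e_a},\quad
\kappa_a=\kappa^{e_a},\quad w_a=u_a-2+u_a^{-1}.
\]
For $\alpha\in R$, let $u^{\alpha*}=u^\alpha$ in the twisted case. In the
untwisted case let $u^{\alpha*}=\prod_iu_{\alpha_i}^{c_i}$, where
$\alpha^\vee=\sum_ic_i\alpha_i^\vee$.

Until the last proof, $q$ and the $u_a$ are indeterminates, and $\F=\C(q)$.
We write $\Exp(F)=\exp\sum_{j\ge1}F_j/j$, where $F_j$ is obtained from $F$ by
raising all variables to the $j$-th power. For
$g=\sum_{\beta\in Q}g_\beta y^\beta$ we set
\[
G[g](z)=\sum_\beta q^{(\beta,\beta)/2}g_\beta z^\beta,\qquad
\CT g=\sum_kg_{k\delta}\,p^k.
\]
Finally, we define three power series:
\begin{align*}
c(x)&=\prod_{a\in S_+}\frac{(q_ax^a;q_a)}{(q_au_ax^a;q_a)}
 =\Exp\Bigl(\sum_{a\in S_+}\frac{q_a(u_a-1)}{1-q_a}x^a\Bigr),\\
\nu(x)&=\prod_{a\in S_+}\frac{(x^a;q_a)(q_ax^a;q_a)}{(x^a/u_a;q_a)(q_au_ax^a;q_a)}
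 =\Exp\Bigl(-\sum_{a\in S_+}\frac{(1-u_a^{-1})(1-q_au_a)}{1-q_a}x^a\Bigr),\\
\Delta(x)&=\frac{\nu(x)}{c(x)^2}
 =\prod_{a\in S_+}(1-x^a)\frac{(q_au_ax^a;q_a)}{(x^a/u_a;q_a)}.
\end{align*}

\section{Difference operators}\label{sec:diff}

Consider formal sums $\sum_{\beta,\gamma\in Q_+}a_{\beta\gamma}X^\beta Y^\gamma$,
multiplied by the rule $Y^\gamma X^\beta=q^{(\beta,\gamma)}X^\beta Y^\gamma$.
For coprime positive integers $k,l$, the elements
\[
Z_{k,l}^\beta=q^{kl(\beta,\beta)/2}X^{k\beta}Y^{l\beta}
\]
are multiplicative in $\beta$, so they can be substituted into $\nu$.

\begin{defn}
Let $A$ be the product of the $\nu(Z_{k,l})$ over all coprime $k,l\ge1$,
arranged so that $l/k$ increases from left to right. Write
$A=\sum\phi_{\beta\gamma}X^\beta Y^\gamma$ and
$\phi(x|s)=\sum\phi_{\beta\gamma}x^\beta s^\gamma$.
\end{defn}

Only finitely many factors affect a given coefficient. If
$\phi_{\beta\gamma}\ne0$, then $\beta$ and $\gamma$ involve the same simple
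roots. Let $\phi^*$ be the result of inverting $q$ and the $u_a$ in $\phi$.

\begin{thm}\label{thm:A}
We have $\phi(x|s)=\phi(s|x)$ and
$A^{-1}=\sum\phi^*_{\beta\gamma}Y^\gamma X^\beta$. Both $\phi_{\beta\gamma}$ and
$\phi^*_{\beta\gamma}$ lie in $u^{-\beta}\F[u]\cap u^{-\gamma}\F[u]$.
Moreover, $\phi$ is the unique power series with $\phi(x|0)=\phi(0|s)=1$
such that
\begin{equation}\label{eq:three}
\phi(x|s)=G\bigl[\phi(x|y)\,\nu(y)\,\phi(y|s)\bigr](xs),
\end{equation}
where $G$ acts on $y$.
\end{thm}

\begin{proof}
The anti-automorphism exchanging $X$ and $Y$ sends $Z_{k,l}$ to $Z_{l,k}$.
It therefore fixes $A$, which gives the symmetry. The anti-automorphism
which fixes $X,Y$ and inverts $q,u_a$ fixes each $Z_{k,l}$ and inverts $\nu$.
It therefore sends $A$ to $A^{-1}$.

Each positive root $a$ involves a simple root of its own length, so $u_a$
divides $u^a$. Hence the coefficient of $x^\beta$ in $\nu^{\pm1}$ lies in
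$u^{-\beta}\F[u]$. Since $k,l\ge1$, the bounds on $\phi$ and $\phi^*$ follow.

Let $\sigma$ be the endomorphism fixing $X$ and sending $Y$ to $Z_{1,1}$, and
let $\sigma'$ be the one fixing $Y$ and sending $X$ to $Z_{1,1}$. They send
$Z_{k,l}$ to $Z_{k+l,l}$ and $Z_{k,k+l}$ respectively. Separating the slopes
less than, equal to and greater than $1$, we get
$A=\sigma(A)\,\sigma'(\nu(X)A)$. If
$\nu(y)\phi(y|s)=\sum_\eta y^\eta g_\eta(s)$, this says that
\[
A=\sum_{\beta,\gamma,\eta}\phi_{\beta\gamma}X^\beta Z_{1,1}^{\gamma+\eta}g_\eta(Y),
\]
which is \eqref{eq:three}. The substitution $y=xs$ strictly raises the total
degree of every nonconstant term of $\phi(x|y)$ and $\phi(y|s)$. So
\eqref{eq:three} determines $\phi$ degree by degree.
\end{proof}

We recall Macdonald's constant term identity in its nonsymmetric form.

\begin{thm}\label{thm:CT}\cite{Ch95}, \cite[\S5.8]{Mac03}
For twisted or untwisted $S$,
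\[
M(p):=\CT\prod_{a\in S_+}\frac{1-x^a}{1-x^a/u_a}
=\Exp\Bigl(\sum_{\alpha\in R_+}\frac{p_\alpha}{1-p_\alpha}\,
\frac{w_\alpha}{u^{\alpha*}}\Bigr).
\]
\end{thm}

\begin{lem}\label{lem:zero}
The coefficients of $\phi$ are regular at $q=0$, and
\[
\phi(x|s)\big|_{q=0}=\prod_{\substack{k,l\ge1\\ \gcd(k,l)=1}}M(x^{k\delta}s^{l\delta}).
\]
\end{lem}

\begin{proof}
We have $(\beta,\beta)\ge0$, with equality only on $\Z\delta$. So regularity
follows from \eqref{eq:three} by induction on the degree, and at $q=0$ the
operator $G$ becomes $\CT$. Since $\CT\nu|_{q=0}=M$, the stated product solves
the resulting equation, again by separating slopes. The solution is unique.
\end{proof}

\begin{defn}
For a dominant weight $\lambda$, with
$\lambda_i=(\lambda,\alpha_i^\vee)\in\Z_{\ge0}$, define $s_\lambda$ by
$s_\lambda^\beta=u^\beta q^{-(\lambda,\beta)}$; in particular $s_0=u$. Set
\[
P_\lambda(x)=c(x)\,\phi(x|s_\lambda).
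\]
\end{defn}

By Theorem \ref{thm:A}, the coefficient of each $x^\beta$ in $P_\lambda$
converges in $\F[[u]]$. The constant term is $1$.

\section{Integral operators}\label{sec:int}

The operator $G$ is integration against a Gaussian. We now show that it
preserves the conditions by which Chalykh \cite{Cha} characterized
Baker--Akhiezer functions.

Fix a simple root $\alpha$ of $S$, with reflection $r$, and an even integer
$m>0$. Define $q^{j\alpha}x$ by
$(q^{j\alpha}x)^\beta=q^{j(\alpha,\beta)}x^\beta$. On the hypersurface
$x^\alpha=q_\alpha^{-j}$, this point equals $rx$.

\begin{defn}
A Laurent polynomial $\chi(x|s)\in\F[Q\times Q]$ is \emph{quasi-invariant} if
$\chi(rx|rs)=\chi(x|s)$ and, for $1\le j\le m$,
\begin{align*}
\chi(x|s)&=s^{j\alpha}\chi(q^{j\alpha}x|s)&&\text{on }x^\alpha=q_\alpha^{-j},\\
\chi(x|s)&=x^{j\alpha}\chi(x|q^{j\alpha}s)&&\text{on }s^\alpha=q_\alpha^{-j}.
\end{align*}
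\end{defn}

We need only the rank one case of Chalykh's theorem.

\begin{thm}\label{thm:BA}\cite{Cha}, \cite[\S3]{CE}
Up to a scalar, there is a unique nonzero quasi-invariant Laurent polynomial
$\chi_0$ in $x^\alpha$ and $s^\alpha$ with both exponents in $[-m/2,m/2]$. It
is symmetric in $x$ and $s$. It can be normalized so that the coefficient of
$x^{-m\alpha/2}$ is $s^{-m\alpha/2}(q_\alpha s^\alpha;q_\alpha)_m$, where
$(z;q)_m=\prod_{0\le i<m}(1-q^iz)$.
\end{thm}

Let $\omega^+$ and $\omega^-$ be the expansions, in powers of $y^\alpha$ and
$y^{-\alpha}$ respectively, of the $r$-invariant function
\[
\omega(y)=y^{m\alpha}\prod_{1\le j\le m}
\frac1{(1-q_\alpha^jy^\alpha)(1-q_\alpha^{-j}y^\alpha)}.
\]

\begin{lem}\label{lem:closed}
If $\chi_1,\chi_2$ are quasi-invariant and $h(y)$ is an $r$-invariant Laurent
polynomial, then
\[
I^+(x|s)=G\bigl[\chi_1(x|y)\,h(y)\,\omega^+(y)\,\chi_2(y|s)\bigr](xs)
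\]
is a quasi-invariant Laurent polynomial.
\end{lem}

\begin{proof}
For any formal series $g(y)$, completing the square gives
\begin{equation}\label{eq:square}
G[y^{j\alpha}g](z)=q_\alpha^{j^2}z^{j\alpha}\,G[g](q^{j\alpha}z)
=q_\alpha^{j^2}z^{j\alpha}\,G[g(q^{j\alpha}y)](z).
\end{equation}
Let $H(y)=\chi_1(x|y)h(y)\chi_2(y|s)$, and define $I^-$ using $\omega^-$ in
place of $\omega^+$. Put $\varepsilon_j=\sum_{k\in\Z}q_\alpha^{jk}y^{k\alpha}$.
Partial fractions and the invariance of $\omega$ show that $\omega^+-\omega^-$
is a linear combination of the $\varepsilon_j-\varepsilon_{-j}$, $1\le j\le m$.

On $y^\alpha=q_\alpha^{-j}$ we have $H(y)=(xs)^{j\alpha}H(q^{j\alpha}y)$. Apply
\eqref{eq:square} with $g=H\varepsilon_{-j}$ and $z=xs$. Since
$y^{j\alpha}\varepsilon_{-j}=q_\alpha^{j^2}\varepsilon_{-j}$ and
$\varepsilon_{-j}(q^{j\alpha}y)=\varepsilon_j$, we obtain
\[
G[H\varepsilon_{-j}](xs)=G[H\varepsilon_j](xs).
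\]
Thus $I^+=I^-$. The exponents of $I^+$ are bounded below in the direction of
$\alpha$ and those of $I^-$ are bounded above, so $I^+$ is a Laurent
polynomial. Since $G$ commutes with $r$, we also have
$I^+(rx|rs)=I^-(x|s)=I^+(x|s)$.

Finally, restrict to $x^\alpha=q_\alpha^{-j}$. This can be done under $G$,
since the coefficient of each monomial in $s$ is a finite sum. There
$\chi_1(x|y)=y^{j\alpha}\chi_1(q^{j\alpha}x|y)$ and
$q_\alpha^{j^2}x^{j\alpha}=1$. So \eqref{eq:square} gives
$I^+(x|s)=s^{j\alpha}I^+(q^{j\alpha}x|s)$. The condition in $s$ is symmetrical.
\end{proof}

Call the sum of the coefficients in $\beta$ of the simple roots other than
$\alpha$ the \emph{depth} of $\beta$. Write $c_\alpha$ and $\nu_\alpha$ for
the factors of $c$ and $\nu$ belonging to $\alpha$. The quotients
$c/c_\alpha$ and $\nu/\nu_\alpha$ are $r$-invariant and have finitely many
terms of each depth.

\begin{lem}\label{lem:qi}
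Specialize $u_a=q_a^{m_a}$, with each $m_a$ even and positive and
$m_\alpha=m$, and let
\[
\chi(x|s)=(xs)^{-m\alpha/2}c_\alpha(x)c_\alpha(s)\phi(x|s).
\]
Then the part of $\chi$ of any given depths in $x$ and $s$ is a
quasi-invariant Laurent polynomial.
\end{lem}

\begin{proof}
We now have $c_\alpha(x)=(q_\alpha x^\alpha;q_\alpha)_m$ and
$y^{m\alpha}\nu_\alpha/c_\alpha^2=\omega^+$. So \eqref{eq:three} becomes
\begin{equation}\label{eq:chi}
\chi(x|s)=G\bigl[\chi(x|y)\,(\nu/\nu_\alpha)(y)\,\omega^+(y)\,\chi(y|s)\bigr](xs).
\end{equation}
The part of depth zero satisfies this equation with $\nu/\nu_\alpha$ omitted.
So does $\chi_0$. Indeed, substituting $\chi_0$ into the right-hand side gives
a quasi-invariant Laurent polynomial with lowest term $(xs)^{-m\alpha/2}$. By
invariance its exponents lie in $[-m/2,m/2]$, so it equals $\chi_0$. By the
uniqueness argument of Theorem \ref{thm:A}, the part of depth zero is $\chi_0$.

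Any other term of $\chi$ has positive depth in both variables, and the
substitution $y=xs$ strictly raises its total depth. Hence \eqref{eq:chi}
expresses each part of $\chi$ of positive depth through parts of smaller
total depth. The result follows by induction from Lemma \ref{lem:closed}.
\end{proof}

\begin{thm}\label{thm:inv}
The series $x^{-\lambda}P_\lambda(x)$ is $W$-invariant. In particular, $P_0$
is a power series in $p$ alone.
\end{thm}

\begin{proof}
Let $\alpha=\alpha_i$. We must show that $x^\beta$ and
$x^{r\beta+\lambda_i\alpha}$ have the same coefficient in $P_\lambda$. Choose
$L\ge\max_j\lambda_j$ and write $u_a=q_a^Lv_a$. By Theorem \ref{thm:A} and
Lemma \ref{lem:zero}, these coefficients lie in $\C[[q,v]]$ after
multiplication by a monomial. It therefore suffices to compare them at
$u_a=q_a^{m_a}$ for all even $m_a>L$, where all sums converge $q$-adically.

At such a point $s_\lambda^\alpha=q_\alpha^j$ with $j=m-\lambda_i\in[1,m]$, so
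$(rs_\lambda)^\alpha=q_\alpha^{-j}$. Lemma \ref{lem:qi} gives
\[
\chi(rx|s_\lambda)=\chi(x|rs_\lambda)=x^{j\alpha}\chi(x|s_\lambda).
\]
Now $P_\lambda$ is a constant multiple of
$(c/c_\alpha)(x)\,x^{m\alpha/2}\chi(x|s_\lambda)$. Hence
$P_\lambda(rx)=x^{-\lambda_i\alpha}P_\lambda(x)$, as required.

For the last claim, translations in $W$ move every element of
$Q_+\setminus\Z\delta$ out of $Q_+$.
\end{proof}

\begin{rem}
Set $x^{\alpha_0}=0$ and $u_a=q_a^{m_a}$. By Lemma \ref{lem:qi},
$c(x)c(s)\phi(x|s)$ is then, up to a monomial, the Baker--Akhiezer function
of $R$ \cite{Cha,CE}, which is an eigenfunction of the Macdonald operators.
By interpolation in $u$, the series $x^{-\lambda}P_\lambda$ reduces at
$x^{\alpha_0}=0$ to a Macdonald polynomial of $R$. This is why we call the
$P_\lambda$ affine Macdonald polynomials. We will not use this fact.
\end{rem}

\section{Roots of unity and the correction factor}\label{sec:roots}

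For a finite root system the polynomial of weight zero is $1$. In the affine
case it is the following product.

\begin{thm}\label{thm:P0}
For twisted or untwisted $S$,
\[
P_0=\Exp\Biggl(\sum_{\alpha\in R_+}
\frac{p_\alpha w_\alpha}{(1-p_\alpha)(1-\kappa_\alpha)}
\Bigl(\frac{\kappa_\alpha}{u^{\alpha*}}
+\frac{q_\alpha}{1-q_\alpha}\bigl(u^\alpha+\kappa_\alpha u^{-\alpha}\bigr)\Bigr)\Biggr).
\]
In the twisted case, this reads
\begin{equation}\label{eq:P0tw}
P_0=\Exp\Biggl(\sum_{\alpha\in R_+}
\frac{p_\alpha w_\alpha\,(q_\alpha u^\alpha+\kappa_\alpha u^{-\alpha})}
     {(1-p_\alpha)(1-q_\alpha)(1-\kappa_\alpha)}\Biggr).
\end{equation}
\end{thm}

Denote the claimed value by $\Pi$. The part of its exponent that depends on
$q$ can be written as a sum over affine roots,
\begin{equation}\label{eq:affsum}
\sum_{a\in S_+}\frac{q_a}{1-q_a}\,\frac{p_a}{1-p_a}\,w_au^a.
\end{equation}
We expand $\log P_0$ and $\log\Pi$ in $p$ and $u$. Statements about their
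dependence on $q$ refer to the coefficients, which are rational functions.

Let $\mathbb T$ be the algebra of sums $\sum a_{\beta\gamma}X^\beta Y^\gamma$
with $a_{\beta\gamma}\in u^{-\beta}\F[[u]]$. It contains $A^{\pm1}$ and
$c(X)^{\pm1}$. It acts on series $\sum a_\eta x^\eta$ with $\eta\in Q_+$ and
$a_\eta\in u^{-\eta}\F[[u]]$, by
\[
X^\beta Y^\gamma\cdot x^\eta=u^\gamma q^{(\gamma,\eta)}x^{\beta+\eta}.
\]
By definition, $P_0=c(X)A\cdot1$.

We begin with an identity on heights of roots. Only the untwisted case has
any content.

\begin{lem}\label{lem:heights}
In the untwisted case,
\[
\sum_{\alpha\in R_+}w_\alpha\bigl(u^{\alpha*}+\kappa/u^{\alpha*}\bigr)
=\sum_{\alpha\in R_+}w_\alpha\bigl(u^\alpha+\kappa/u^\alpha\bigr).
\]
\end{lem}

\begin{proof}
Put
\[
E=\sum_{\alpha>0}(1-u_\alpha)u^\alpha,\qquad
F=n+\sum_{\alpha>0}(1-u_\alpha^{-1})u^\alpha,
\]
so that $\sum w_\alpha u^\alpha=n-E-F$. Define $E^\vee,F^\vee$ in the same way
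with $u^{\alpha*}$. Both $\Exp E$ and $\Exp E^\vee$ equal the Poincar\'e
polynomial of the finite Weyl group \cite{Mac72}, so $E=E^\vee$. It remains
to check that $F^\vee=\kappa\bar F$, where the bar inverts the parameters;
this also gives $F=\kappa\bar F^\vee$.

Write $y$ and $z$ for the parameters of the long and short roots. For $B_n$
we have $\kappa=y^{2n-2}z^2$ and
\[
F=z\sum_{i=0}^{n-1}y^i+z^2\sum_{i=1}^{n-1}(y^{2i-1}-y^{i-1}),\qquad
F^\vee=\sum_{i=0}^{n-1}(y^i-y^{2i})+z\sum_{i=n-1}^{2n-2}y^i.
\]
For $C_n$, with the roles of $y$ and $z$ exchanged, $\kappa$ is the same and
$F$ and $F^\vee$ are swapped. For $G_2$ and $F_4$ we have respectively
\begin{align*}
\kappa&=y^3z^3,& F&=z+yz^2+y^2z^3-z^3,\\
\kappa&=y^6z^6,& F&=z+yz^3+y^2z^3+y^3z^4+y^3z^5+y^5z^6-z^4-y^2z^6,
\end{align*}
and $F^\vee$ is obtained by exchanging $y$ and $z$. In each case
$F^\vee=\kappa\bar F$.
\end{proof}

\begin{lem}\label{lem:ends}
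The series $P_0$ is regular at $q=0$ and at $q=\infty$, and agrees with $\Pi$
at both points.
\end{lem}

\begin{proof}
At $q=0$ we have $c=1$. So Lemma \ref{lem:zero} and Theorem \ref{thm:CT} give
\[
P_0\big|_{q=0}=\prod_{\gcd(k,l)=1}M(p^k\kappa^l)
=\Exp\Bigl(\sum_{\alpha>0}
\frac{p_\alpha\kappa_\alpha w_\alpha/u^{\alpha*}}{(1-p_\alpha)(1-\kappa_\alpha)}\Bigr)
=\Pi\big|_{q=0}.
\]

The coefficients of $\phi$ itself have poles at $q=\infty$, so there we use
the inverse operator. By Theorem \ref{thm:inv}, $P_0(X)$ is central, and hence
$P_0^{-1}=A^{-1}\cdot c(x)^{-1}$. In the formula for $A^{-1}$ in Theorem
\ref{thm:A}, $Y^\gamma$ stands on the left, and it acts on $x^{k\delta}$ simply
by $u^\gamma$. Therefore
\[
P_0^{-1}=\CT\bigl[\phi^*(x|u)\,c(x)^{-1}\bigr].
\]
Let $M^*$ be $M$ with its parameters inverted. At $q=\infty$, Lemma
\ref{lem:zero} shows that $\phi^*(x|u)$ is regular, with value
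$\prod M^*(p^k\kappa^l)$. The series $c^{-1}$ is also regular there, with value
$\prod_{a>0}(1-x^a)/(1-u_ax^a)$, whose constant term is $M^*(p)$. Thus
\[
P_0\big|_{q=\infty}=\Exp\Bigl(-\sum_{\alpha>0}
\frac{p_\alpha w_\alpha u^{\alpha*}}{(1-p_\alpha)(1-\kappa_\alpha)}\Bigr).
\]
This equals $\Pi|_{q=\infty}$, immediately in the twisted case and by Lemma
\ref{lem:heights} in the untwisted case.
\end{proof}

Now let $\zeta$ be a root of unity, and write $\res_\zeta f$ for the residue
of $f\,dq/q$ at $\zeta$. Let $N_a$ be the order of $\zeta^{d_a}$, and set
\[
S_\zeta=\{N_aa:a\in S\},\qquad u_{N_aa}=u_a^{N_a},
\]
keeping the same inner product. If all the $N_a$ are equal, $S_\zeta$ is a
dilate of $S$. Otherwise it is a dilate of an affinization of $R^\vee$, twisted
if $S$ is untwisted and untwisted if $S$ is twisted. Rescaling the inner
product only replaces $q$ by a power of $q$, so all our constructions apply
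to $S_\zeta$. Its simple roots are the $N_{\alpha_i}\alpha_i$, and its root
lattice $Q_\zeta$ satisfies
\begin{equation}\label{eq:central}
\zeta^{(\beta,\gamma)}=1\qquad(\beta\in Q_\zeta,\ \gamma\in Q).
\end{equation}

\begin{lem}\label{lem:frob}
The poles of $\log P_0$ in $\C^*$ are simple and lie at roots of unity. With
the root system indicated by a superscript,
\[
\res_\zeta\log P_0^S=\res_1\log P_0^{S_\zeta}.
\]
The same statements hold for $\Pi$.
\end{lem}

\begin{proof}
The only denominators in the construction are products of factors $1-q^j$.
Observe that
\begin{equation}\label{eq:res}
\res_\zeta\frac1{j(1-q_a^j)}=
\begin{cases}-2/(ja,ja)&\text{if }N_a\mid j,\\0&\text{otherwise.}\end{cases}
\end{equation}
The nonzero value depends only on the vector $ja$, which is a multiple of the
root $N_aa$ of $S_\zeta$. Applied to \eqref{eq:affsum}, this proves the claim
for $\Pi$.

Let $\g\subset\mathbb T$ consist of the sums with $a_{0\gamma}=0$ whose
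coefficients are regular at $\zeta$, except that $a_{\beta\gamma}$ may have a
simple pole when $\beta,\gamma\in Q_\zeta$. We have
\[
[X^\beta Y^\gamma,X^{\beta'}Y^{\gamma'}]
=\bigl(q^{(\gamma,\beta')}-q^{(\gamma',\beta)}\bigr)X^{\beta+\beta'}Y^{\gamma+\gamma'}.
\]
By \eqref{eq:central}, this vanishes at $\zeta$ whenever
$\beta,\gamma\in Q_\zeta$. Hence $\g$ is a pronilpotent Lie algebra, and its
regular elements form an ideal. Moreover, $\res_\zeta$ is a homomorphism from
$\g$ to the Lie algebra $\mathfrak p$ of series on $Q_\zeta\times Q_\zeta$ with
bracket
\[
\{x^\beta s^\gamma,x^{\beta'}s^{\gamma'}\}
=\bigl((\gamma,\beta')-(\gamma',\beta)\bigr)x^{\beta+\beta'}s^{\gamma+\gamma'}.
\]

By \eqref{eq:res}, the elements $\log c(X)$ and $\log\nu(Z_{k,l})$ lie in
$\g$. When $N_a\mid j$, we have $q_a^j=1$ at $q=\zeta$, and the power of $q$ in
$Z_{k,l}^{ja}$ is also $1$ there. So the residues of these elements at $\zeta$
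are exactly the residues at $1$ of the corresponding elements for $S_\zeta$.
By the Baker--Campbell--Hausdorff formula, $c(X)A=\exp B$ with $B\in\g$, and
$\res_\zeta B^S=\res_1B^{S_\zeta}$.

Let $\g_0\subset\g$ be the subalgebra of series in $X$ alone, and let $\g_1$
be the subalgebra annihilating the vector $1$. Substituting $u^\gamma$ for
$Y^\gamma$ preserves $\g$, so $\g=\g_0\oplus\g_1$. Similarly, $\mathfrak p$ is the
direct sum of two subalgebras, the series in $x$ alone and the series
vanishing at $s=u$. The map $\res_\zeta$ respects these decompositions.

By induction on the height of $\beta$, there is a unique factorization
\[
\exp B=\exp B_0\,\exp B_1,\qquad B_i\in\g_i.
\]
Applying both sides to $1$ gives $\log P_0=B_0$, so $\log P_0$ has at most a
simple pole at $\zeta$. Its residue is obtained from $\res_\zeta B$ by the
corresponding factorization in the group of $\mathfrak p$. The Lie algebra
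$\mathfrak p$, its decomposition and the element $\res_\zeta B$ are the same
for $(S,\zeta)$ as for $(S_\zeta,1)$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:P0}]
Let $\Lambda^S=\log(P_0/\Pi)$. By Lemmas \ref{lem:ends} and \ref{lem:frob},
its coefficients vanish at $q=0$ and $q=\infty$, have only simple poles at
roots of unity, and satisfy $\res_\zeta\Lambda^S=\res_1\Lambda^{S_\zeta}$.

Suppose that $\Lambda^S=O(p^k)$ for every $S$; this holds for $k=1$. The
minimal imaginary root of $S_\zeta$ is $N_{\alpha_0}\delta$. If
$N_{\alpha_0}>1$, then $\Lambda^{S_\zeta}=O(p^{2k})$, so the coefficient of
$p^k$ in $\Lambda^S$ has no pole at $\zeta$.

If $S$ is twisted, then $\alpha_0$ is short, and this applies to every
$\zeta\ne1$. A rational function with at most one simple pole which vanishes
at $0$ and $\infty$ is zero. So $\Lambda^S=O(p^{k+1})$ for all twisted $S$.

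If $S$ is untwisted, then $N_{\alpha_0}=1$ and $\zeta\ne1$ force $S_\zeta$ to
be twisted. By the case just proved, there is again no pole except possibly
at $1$, and $\Lambda^S=O(p^{k+1})$. The theorem follows by induction.
\end{proof}

\section{The Macdonald--Mehta integral}

We now specialize both sets of variables in \eqref{eq:three}. All resulting
series converge in $\F[[u]]$. Indeed, after the substitution $x=s_\mu$,
$s=s_\lambda$, Theorem \ref{thm:A} shows that the term of $\phi$ indexed by
$(\beta,\gamma)$ has degree at least $\max(|\beta|,|\gamma|)$ in $u$. On the
right-hand side of \eqref{eq:three}, the coefficient of $y^\eta$ has degree at
least $-|\eta|$, and $y^\eta$ is replaced by a monomial of degree $2|\eta|$.

We write $P_0(p)$ for the product of Theorem \ref{thm:P0}, regarded as a
function of $p$ with $\kappa=u^\delta$ fixed. For a dominant weight $\lambda$
we put $K=(\lambda,\delta)$.

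\begin{thm}\label{thm:eval}
For twisted or untwisted $S$ and dominant weights $\lambda,\mu$,
\[
G[P_\lambda P_\mu\Delta](s_\lambda s_\mu)
=\frac{P_\lambda(s_\mu)}{c(s_\mu)}=\frac{P_\mu(s_\lambda)}{c(s_\lambda)}.
\]
In particular, we have the product formulas
\begin{align}
P_\lambda(u)&=P_0(\kappa q^{-K})\prod_{a\in S_+}
\frac{(u_au^a;q_a^{-1})_{(\lambda,a^\vee)}}{(u^a;q_a^{-1})_{(\lambda,a^\vee)}},
\label{eq:princ}\\
G[P_\lambda\Delta](us_\lambda)&=
\frac{P_0(\kappa q^{-K})}{P_0(\kappa^2q^{-K})\,c(s_\lambda)}.\label{eq:kadell}
\end{align}
\end{thm}

\begin{proof}
By \eqref{eq:three} and the symmetry of $\phi$, all three expressions in the
first display equal $\phi(s_\mu|s_\lambda)$. Take $\mu=0$. Then
$P_0(s_\lambda)=P_0(\kappa q^{-K})$, and $c(u)/c(s_\lambda)$ is the product in
\eqref{eq:princ}. For \eqref{eq:kadell}, note that a series in $y^\delta$ can
be taken outside $G$.
\end{proof}

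\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $S$ be twisted, so that $u^\delta=u_\vartheta u^\vartheta=\kappa$. The case
$\lambda=0$ of \eqref{eq:kadell} is
\begin{equation}\label{eq:mm}
G[\Delta](u^2)=\frac{P_0(\kappa)}{P_0(\kappa^2)^2\,c(u)}.
\end{equation}

Substitute $x^\beta=u^{2\beta}z^\beta$ in $\Delta$, with $z^\delta=1$, so that
$p=\kappa^2$. The roots $\alpha+kd_\alpha\delta$ for $k\ge0$ and
$-\alpha+kd_\alpha\delta$ for $k\ge1$ together contribute
\[
\theta(x^\alpha;p_\alpha)\,
\frac{\Gamma_\alpha(x^\alpha/u_\alpha)}{\Gamma_\alpha(q_\alpha u_\alpha x^\alpha)}.
\]
So $\Delta$ becomes the product in the integrand. Since $u_a$ divides $u^a$,
it is holomorphic on the polydisc $|u_\alpha|<1$, uniformly for $z$ in the
torus. Integration against the lattice sum replaces $z^\beta$ by
$q^{(\beta,\beta)/2}$. Thus the left-hand side of \eqref{eq:mm} is the Taylor
series in $u$ of the integral.

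The right-hand side of \eqref{eq:mm} is a product over $\alpha\in R_+$. Fix
$\alpha$, write $v=u_\alpha$ and $b=u^\alpha$, and drop the subscript $\alpha$
on $p,q,\kappa$. By \eqref{eq:P0tw} and the identity
\[
\frac{\kappa}{1-\kappa}-\frac{2\kappa^2}{1-\kappa^2}=\frac{\kappa(1-\kappa)}{1-p},
\]
the factor belonging to $\alpha$ is $\Exp$ of
\begin{align*}
&\frac{(1-v)^2v^{-1}\kappa\,(qb+\kappa/b)+q(1-v)(1+\kappa)(b+\kappa/b)}{(1-p)(1-q)}\\
&\qquad=(1-v)\frac{qb+p/(vb)}{(1-p)(1-q)}
+(1-v)\frac{q\kappa b/v+\kappa/b}{(1-p)(1-q)}
-(1-v)\frac{\kappa/b}{1-\kappa}.
\end{align*}
Now
\[
\Gamma(y;p,q)=\Exp\Bigl(\frac{y-pq/y}{(1-p)(1-q)}\Bigr).
\]
So the three terms give, respectively,
\[
\frac{\Gamma(qb;p,q)}{\Gamma(qvb;p,q)},\qquad
\frac{\Gamma(q\kappa b/v;p,q)}{\Gamma(q\kappa b;p,q)},\qquad
\frac{(\kappa/b;\kappa)}{(\kappa v/b;\kappa)}.
\]
Every monomial occurring in the three terms has nonnegative exponents and
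positive degree in $u$, so this product is holomorphic on the same polydisc.
The two sides of the theorem thus have the same Taylor series there, and are
equal.
\end{proof}

\begin{rem}
Equation \eqref{eq:mm} also holds for untwisted $S$. When $R$ is not simply
laced, this gives a second evaluation, in which all roots have the same nome
$p$. More generally, \eqref{eq:kadell} inserts an arbitrary affine Macdonald
polynomial into the integral and changes the balancing condition to
$p=\kappa^2q^{-K}$. We have proved this last identity as one of formal power
series in $u$.
\end{rem}

\end{document}
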